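# Real zeros of random trigonometric polynomials: a central limit theorem and the fourth-moment threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem and the variance asymptotics for the number of real zeros of a random trigonometric polynomial with independent standardized coefficients. We assume only that the fourth powers of the coefficients are uniformly integrable; their laws may be discrete and need not be identical. For identically distributed coefficients the condition is sharp: the variance is of linear order if and only if the fourth moment is finite. For heavier, regularly varying tails we obtain stable limit laws.

## 1. Introduction

Let $Y_k=(Y_k^1,Y_k^2)$, $k\ge1$, be independent random vectors with mean zero and identity covariance matrix. We call such a family *normalized*. Fix an interval $I\subset[0,2\pi)$ of length $2\pi\ell$, where $0<\ell\le1$. Let $N_n$ be the number of zeros in $I$ of
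$$p_n(x)=\sum_{k=1}^n \big(Y_k^1\cos kx+Y_k^2\sin kx\big).$$
Zeros may be counted with or without multiplicity. We put $N_n=0$ if $p_n\equiv0$, so that always $N_n\le 2n$.

### Known results

- **Gaussian coefficients.** For $\ell=1$, Granville and Wigman [GW] proved that $\operatorname{Var}N_n/n\to c_G\approx0.558$ and that $N_n$ is asymptotically normal. Azaïs and León [AL] gave a Wiener chaos proof, and Huang, Su and Wang [HSW] obtained a rate.
- **Coefficients with a smooth component.** Bally, Caramellino and Poly [BCP] assumed a uniform Doeblin condition, uniformly bounded moments of all orders, and convergence of the third and fourth moments. For $I=(0,\pi)$ they showed that $\lim\operatorname{Var}N_n/n$ equals its Gaussian value plus $\frac1{60}\lim_k(\mathbb E|Y_k|^4-8)$.
- **I.i.d. coefficients.** Do, H. Nguyen and O. Nguyen [DNN] removed the Doeblin condition when all the $Y_k^i$ are i.i.d. copies of a variable $\xi$ with $\mathbb E|\xi|^{M_0}<\infty$, for a sufficiently large $M_0$. For $\ell=1$ the limit is $c_G+\frac2{15}(\mathbb E\xi^4-3)$.

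To our knowledge, no limit law for the fluctuations of $N_n$ was known for any non-Gaussian coefficient distribution. Angst and Poly [AP] proved a central limit theorem (CLT) for smooth integral functionals of $p_n$, a class that does not contain $N_n$. Aguirre and H. Nguyen recently proved a CLT for Weyl polynomials. They state the CLT for subgaussian coefficients as a conjecture for several ensembles, including this one, and suggest that $2+\varepsilon$ moments might suffice [AN, Conjecture 1.2 and its footnote].

### New results

Put
$$\mu_n=\frac{2\ell n}{\sqrt3},\qquad \omega_k=\frac{3k^2}{n^2}-1,\qquad L_n=\frac{\ell}{2\sqrt3}\sum_{k=1}^n\omega_k\big(|Y_k|^2-2\big),\qquad \tau^2=\ell c_G-\frac{4\ell^2}{15}>0 .$$
Note that $\frac1n\sum\omega_k\to0$ and $\frac1n\sum\omega_k^2\to\frac45$.

**Theorem 1.** *Let $(Y_k)$ be normalized, and suppose that $(|Y_k|^4)$ is uniformly integrable.*

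*(a) We have $\mathbb EN_n=\mu_n+o(\sqrt n)$ and*
$$\frac{\operatorname{Var}N_n}{n}=\ell c_G+\frac{\ell^2}{12n}\sum_{k=1}^n\omega_k^2\big(\mathbb E|Y_k|^4-8\big)+o(1)\ \ge\ \tau^2+o(1).$$

*(b) $(N_n-\mathbb EN_n)/\sqrt{\operatorname{Var}N_n}$ converges in law to $\mathcal N(0,1)$.*

*(c) $(N_n-\mu_n-L_n)/\sqrt n$ converges in law to $\mathcal N(0,\tau^2)$ and is asymptotically independent of $L_n/\sqrt n$.*

Part (a) contains the main theorems of [BCP] and [DNN]. Part (b) proves the conjecture for this ensemble, and is new even for random signs. Part (c) shows that all the non-universality comes from the explicit sum $L_n$.

**Theorem 2.** *Let $(Y_k)$ be normalized and identically distributed. Then, with no further assumption,*
$$\lim_{n\to\infty}\frac{\operatorname{Var}N_n}{n}=\ell c_G+\frac{\ell^2}{15}\big(\mathbb E|Y_1|^4-8\big)\in(0,\infty].$$
*In particular, $\operatorname{Var}N_n=O(n)$ if and only if $\mathbb E|Y_1|^4<\infty$.*

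**Theorem 3.** *Let $(Y_k)$ be normalized and identically distributed, with $\mathbb E|Y_1|^4=\infty$. Suppose that $a_n^{-1}\sum_{k\le n}(|Y_k|^2-2)$ converges in law to $\mathcal L(1)$, where $a_n>0$ and $\mathcal L$ is a nondegenerate centered $\alpha$-stable Lévy process with $1<\alpha\le2$. Then*
$$\frac{N_n-\mu_n}{a_n}\ \Longrightarrow\ \frac{\ell}{2\sqrt3}\int_0^1(3u^2-1)\,d\mathcal L(u).$$

For example, i.i.d. coefficients with $\mathbb P(|\xi|>x)\sim cx^{-q}$, $2<q<4$, give non-Gaussian fluctuations of order $n^{2/q}$. So no moment of order below four suffices for the CLT.

### Method and credits

We use the following ideas from earlier work:

- the combination of the Kac–Rice formula with an Edgeworth expansion, and the parity cancellation in it [BCP];
- a cruder comparison on a thin set of exceptional pairs of points [DNN];
- the Hermite expansion of the zero count [AL];
- the passage from Hermite polynomials to multilinear forms [AP], followed by an invariance principle as in [MOO].

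A statistic analogous to $L_n$ appears in Kawada's variance formula for the zeros of Kac polynomials in the unit disc [K].

Three further points make the proof work. First, we regularize the Kac–Rice formula only slightly below the scale $n^{-1/2}$. The required bound on characteristic functions then follows from averaging over the position (Lemma 6), for arbitrary independent coefficients. Second, we apply the Edgeworth expansion to the *difference* between the zero count and its Hermite truncation, which gives an $L^2$ approximation of $N_n$ itself. Third, all errors are measured against $\sum_k\mathbb E|Y_k|^4$, so the same approximation applies to truncated heavy-tailed coefficients.

## 2. The main approximation

We first work with triangular arrays, in which the laws of $Y_1,\dots,Y_n$ may depend on $n$. A normalized array is *admissible* if it is the standard Gaussian array $G$, or if there are a constant $b\ge1$ and numbers $T_n=o(\sqrt n)$ such that, for large $n$ and all $k\le n$,
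$$|Y_k|\le T_n,\qquad \mathbb E\big[|Y_k|^2;|Y_k|>b\big]\le\tfrac18 .$$
The second condition also holds for $G$.

In Sections 2–5 the array is admissible and $n$ is large. Constants $c,C$ and $o(\cdot)$ terms may depend on the array and on fixed parameters, such as $M$ below. They are uniform in all other variables.

Put
$$B=\sum_{k\le n}\mathbb E|Y_k|^4\ge4n,\qquad \beta=B/n^2,\qquad \zeta_k=|Y_k|/\sqrt n .$$
Admissibility and the Cauchy–Schwarz inequality give
$$\max_k\mathbb E|Y_k|^4=o(n),\quad \frac4n\le\beta=o(1),\quad \sum_k\mathbb E\zeta_k^3\le\sqrt{2\beta},\quad \sum_k\mathbb E\zeta_k^d=o(\beta)\ \ (d\ge5).\tag{1}$$
Also $\mathbb E\zeta_k^de^{a\zeta_k}\le C\,\mathbb E\zeta_k^d$ for fixed $a,d\ge0$.

A *multilinear form of degree $m$* is a sum $\sum a(k_1,i_1;\dots;k_m,i_m)Y_{k_1}^{i_1}\cdots Y_{k_m}^{i_m}$ whose kernel $a$ is symmetric and vanishes unless $k_1,\dots,k_m$ are distinct. Such forms are centered, and their covariances are the same for all normalized arrays. Those of degree at least two are orthogonal to $L_n$.

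**Proposition 4.** *For even $M\ge2$ there are polynomials $P_{n,M}$ in $Y_1,\dots,Y_n$, whose coefficients do not depend on the laws, and numbers $\eta_M\to0$ and $\tau_M\to\tau$, with the following properties.*

*(i) $n^{-1/2}P_{n,M}$ is a sum of multilinear forms of degrees $m=2,4,\dots,M$, whose kernels satisfy*
$$|a|\le Cn^{(1-m)/2}\sum_{\pm}\big(1+|\pm k_1\pm\dots\pm k_m|\big)^{-1}.\tag{2}$$

*(ii) $\mathbb EP_{n,M}^2/n\to\tau_M^2$ as $n\to\infty$.*

*(iii) For every admissible array,*
$$\|N_n-\mu_n-L_n-P_{n,M}\|_2\le\eta_M\sqrt n+o(\sqrt B).$$

### Notation for the proof

Let $\mathbb T=\mathbb R/2\pi n\mathbb Z$ and $J=nI$. Put $f(t)=n^{-1/2}p_n(t/n)$ and $\lambda^2=n^{-3}\sum_{k\le n} k^2$. Then $3^{-1/2}\le\lambda\le1$ and $\lambda=3^{-1/2}+O(1/n)$. With $O_x$ denoting rotation by the angle $x$, set
$$S(t)=\big(f(t),f'(t)/\lambda\big)=\sum_kX_k(t),\qquad X_k(t)=\frac{C_k(t)Y_k}{\sqrt n},\qquad C_k(t)=\operatorname{diag}\Big(1,\frac k{n\lambda}\Big)O_{-kt/n}.$$
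The vector $S(t)$ has identity covariance. The matrix $R(s-t)=\mathbb ES(s)S(t)^{\mathsf T}$ does not depend on the laws, and summation by parts gives
$$\|R(u)\|\le C/(1+|u|)\qquad(|u|\le\pi n).\tag{3}$$

By Rosenthal's inequality and (1), each $f^{(j)}(t)$ has bounded moments of every order. This remains true if some of the $Y_k$ are deleted or replaced by Gaussians. On a unit interval we have $\sup|g|\le\int(|g|+|g'|)$. Hence, for intervals $A$ of length at most 1,
$$F_m(A):=\max_{j\le m}\sup_A|f^{(j)}|\quad\text{has bounded moments of every order.}\tag{4}$$

For a pair $(s,t)$ let $\mathbf X_k=(X_k(s),X_k(t))\in\mathbb R^4$, so that $|\mathbf X_k|\le3\zeta_k$. Let $\gamma=\gamma(s,t)$ be the Euclidean norm of the tensor $\sum_k\mathbb E\mathbf X_k^{\otimes3}$. By (1), $\gamma\le C\sqrt\beta$. Define
$$\rho(s,t)=\gamma^2+\|R(s-t)\|\,(\gamma+\beta).$$
We claim that
$$\iint_{\mathbb T^2}\big(\rho+o(\beta)\big)\,ds\,dt=o(B).\tag{5}$$
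Each entry of the tensor is a sum of boundedly many expressions $n^{-3/2}\sum_kb_ke^{ik(js+j't)/n}$, where $j+j'$ is odd and $|b_k|\le C\mathbb E|Y_k|^3$. Since $(j,j')\ne(0,0)$, these exponentials are orthogonal on $\mathbb T^2$. Therefore
$$\iint\gamma^2\le \frac Cn\sum_k(\mathbb E|Y_k|^3)^2\le \frac{CB}n .$$
By (3), $\iint\|R\|^2\le Cn$. Cauchy–Schwarz now gives $\iint\rho\le C(B/n+\sqrt B+B/\sqrt n)$, which proves (5).

## 3. Characteristic functions

Let $\varphi_k(v)=\mathbb Ee^{iv\cdot Y_k}$. Splitting the Taylor remainder at $|Y_k|=b$ gives $|\varphi_k(v)-1+|v|^2/2|\le b|v|^3/3+|v|^2/8$. With $v_0=3/(8b)$, it follows that
$$|\varphi_k(v)|\le1-|v|^2/4\qquad(|v|\le v_0).\tag{6}$$
Let $\widetilde Y_k$ be the difference of two independent copies of $Y_k$, and put
$$\psi_k(v)=1-|\varphi_k(v)|^2=\mathbb E\big(1-\cos(v\cdot\widetilde Y_k)\big).$$
This function is 2-Lipschitz. At $|v|=v_0$ we have $v_0^2/4\le\psi_k(v)\le v_0^2/8+2\mathbb P(|\widetilde Y_k|>\frac12)$, so
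$$\mathbb P(|\widetilde Y_k|>\tfrac12)\ge v_0^2/16.\tag{7}$$

For an interval $A$, let $N(A)$ be the number of zeros of $f$ in $A$. Let $N'(A)$ be the number of zeros of $f'$ in $\overline A$, with multiplicity. Both are set to zero if $f\equiv0$. Thus $N_n=N(J)$ and $N(A)\le1+N'(A)$.

**Lemma 5.** *(a) Let $V=(f^{(j_1)}(t),\dots,f^{(j_d)}(t))$, with fixed distinct $j_1,\dots,j_d\ge0$. Then $\sup_x\mathbb P(|V-x|\le r)\le Cr^d$ for $r\ge n^{-1/2}$.*

*(b) Let $A$ have length $h\in[1/n,1]$. Then $\mathbb P(N'(A)\ge m\text{ or }f\equiv0)\le C_mh^{m/2}$.*

*(c) For $|A|\le1$, the variable $N'(A)$ has bounded moments of every order.*

*Proof.* (a) We have $\operatorname{Var}(\xi\cdot V)=\frac1n\sum_k|\sum_l\xi_l(ik/n)^{j_l}|^2\ge c|\xi|^2$, because these Riemann sums converge to a positive definite form. By (6), $|\mathbb Ee^{i\xi\cdot V}|\le e^{-c|\xi|^2}$ for $|\xi|\le c\sqrt n$. Esseen's inequality [E] states that
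$$\sup_x\mathbb P(|V-x|\le r)\le C_dr^d\int_{|\xi|\le1/r}|\mathbb Ee^{i\xi\cdot V}|\,d\xi .$$
This proves the claim for $r\ge Cn^{-1/2}$, and hence for $r\ge n^{-1/2}$ with a larger constant.

(b) On this event each of $f',\dots,f^{(m)}$ vanishes in $\overline A$, by Rolle's theorem. So either $F_{m+1}(A)>h^{-1/2}$, or all these derivatives are at most $\sqrt h$ in absolute value at the midpoint of $A$. Apply (4) and (a).

(c) Divide a unit interval into $q\le n$ equal parts. By (b), $\mathbb P(N'(A)\ge mq)\le C_mq^{1-m/2}$. Since $N'(A)\le2n$ and $m$ is arbitrary, the claim follows. ∎

From now on,
$$\varepsilon=10^{-4},\qquad K=n^{2\varepsilon},\qquad\delta_n=n^{-1/2-\varepsilon}.$$

**Lemma 6.** *There is a set $\mathcal B\subset\mathbb T^2$, whose 2-neighbourhood has area $O(K^8n)$, such that for $(s,t)\notin\mathcal B$ we have $\|R(s-t)\|\le\frac12$ and*
$$\sum_k\big(1-|\mathbb Ee^{i\xi\cdot\mathbf X_k}|^2\big)\ge c\min(|\xi|^2,n)\qquad(\xi\in\mathbb R^4,\ |\xi|\le K\sqrt n).\tag{8}$$

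*Proof.* By (3), $\|R(s-t)\|\le\frac12$ outside a strip of bounded width around the diagonal. Include this strip in $\mathcal B$.

Write $\xi=\sqrt n\,u$ with $u=(u_1,u_2)\in\mathbb R^2\times\mathbb R^2$. The left side of (8) equals $nD(s,t,u)$, where
$$D(s,t,u)=\frac1n\sum_k\psi_k\big(C_k(s)^{\mathsf T}u_1+C_k(t)^{\mathsf T}u_2\big).$$
If $|u|\le v_0/3$, all the arguments have norm at most $v_0$. Outside the strip, the covariance matrix of $(S(s),S(t))$ is at least $\frac12\mathrm{Id}$. So (6) gives $D\ge|u|^2/8$.

Now fix $u$ with $v_0/3\le|u|\le K$. By symmetry assume $|u_1|\ge v_0/5$, and fix $t$. Then $D=\frac1n\sum_kg_k(ks/n)$, where
$$g_k(x)=\psi_k(O_xv_k+b_k),\qquad v_k=\operatorname{diag}(1,k/(n\lambda))\,u_1,\qquad b_k=C_k(t)^{\mathsf T}u_2 .$$
The functions $g_k$ are nonnegative and $2\pi$-periodic, and $|g_k'|\le CK$. In terms of the Bessel function $J_0$, their means are
$$\hat g_k(0)=1-\mathbb E\big[J_0(|v_k||\widetilde Y_k|)\cos(b_k\cdot\widetilde Y_k)\big].$$
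For $k\ge n/2$ we have $|v_k|\ge v_0/10$. Since $\sup_{r\ge v_0/20}|J_0(r)|<1$, (7) gives $\hat g_k(0)\ge8c_0$ for these $k$, with a constant $c_0>0$. Hence the mean $\overline D$ of $D$ over $s\in\mathbb T$ is at least $4c_0$.

For each integer $j\ne0$, the functions $e^{ijks/n}$, $1\le k\le n$, are orthonormal in $L^2(\mathbb T,ds/2\pi n)$. In the norm of this space, the triangle inequality, Cauchy–Schwarz and Parseval give
$$\|D-\overline D\|\le\frac1n\sum_{j\ne0}\Big(\sum_k|\hat g_k(j)|^2\Big)^{1/2}\le\frac Cn\Big(\sum_{k,j}j^2|\hat g_k(j)|^2\Big)^{1/2}\le\frac{CK}{\sqrt n}.$$
By Chebyshev's inequality and integration in $t$, the set $\{(s,t):D(s,t,u)\le3c_0\}$ has area $O(K^2n)$.

Let $D_*(s,t)$ be the minimum of $D$ over $v_0/3\le|u|\le K$. Since $D$ is $C$-Lipschitz in $u$, a net of $O(K^4)$ values of $u$ shows that $\{D_*\le2c_0\}$ has area $O(K^6n)$. Since $D_*$ is $CK$-Lipschitz, this set contains a disc of radius $c/K$ around every point of $\{D_*\le c_0\}$. A maximal 1-separated subset of $\{D_*\le c_0\}$ therefore has $O(K^8n)$ points. So the 2-neighbourhood of $\{D_*\le c_0\}$ has area $O(K^8n)$. Adding $\{D_*\le c_0\}$ to $\mathcal B$ completes the proof. ∎

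Call $s$ *regular* if $(s,t)\notin\mathcal B$ for some $t$. The irregular points have measure $O(K^8)$.

Let $Z=(z,w)=a+i\xi\in\mathbb C^2\times\mathbb C^2$, where always $|a|\le2$. Dot products are bilinear. Put
$$\Lambda(Z)=\mathbb Ee^{z\cdot S(s)+w\cdot S(t)},\qquad\Lambda^G(Z)=\exp\big(\tfrac12z\cdot z+\tfrac12w\cdot w+z\cdot R(s-t)w\big).$$
Write $e^{a\cdot\mathbf X_k}=1+a\cdot\mathbf X_k+O(\zeta_k^2e^{6\zeta_k})$. Since $\mathbf X_k$ is centered, $\mathbb E[(a\cdot\mathbf X_k)e^{i\xi\cdot\mathbf X_k}]=O(|\xi|/n)$. Therefore
$$|\mathbb Ee^{Z\cdot\mathbf X_k}|\le|\mathbb Ee^{i\xi\cdot\mathbf X_k}|+\frac{C(1+|\xi|)}n\le1-\frac{1-|\mathbb Ee^{i\xi\cdot\mathbf X_k}|^2}{2}+\frac{C(1+|\xi|)}n.\tag{9}$$
In particular $|\Lambda(Z)|\le\Lambda(a)\le C$ for all $\xi$. As $K\sqrt n=o(n)$, (8) and (9) also give
$$|\Lambda(Z)|\le Ce^{-c|Z|^2}+Ce^{-cn}\qquad\big((s,t)\notin\mathcal B,\ |\xi|\le K\sqrt n\big).\tag{10}$$

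**Lemma 7.** *For $(s,t)\notin\mathcal B$ and $|\xi|\le K\sqrt n$,*
$$\big|\Lambda(Z)-\Lambda^G(Z)(1+\kappa(Z))\big|\le\big(C\gamma^2+o(\beta)\big)e^{-c|Z|^2}+Ce^{-cn}.$$
*Here $\kappa=\kappa_3+\kappa_4$, where $\kappa_3$ and $\kappa_4$ are homogeneous polynomials of degrees 3 and 4, with coefficients $O(\gamma)$ and $O(\beta)$ respectively.*

*Proof.* Take
$$\kappa_3=\frac16\sum_k\mathbb E(Z\cdot\mathbf X_k)^3,\qquad\kappa_4=\sum_k\Big[\frac1{24}\mathbb E(Z\cdot\mathbf X_k)^4-\frac18\big(\mathbb E(Z\cdot\mathbf X_k)^2\big)^2\Big].$$
Since $\|R\|\le\frac12$, we have $|\Lambda^G(Z)|\le Ce^{-|Z|^2/4}$. If $|Z|>\beta^{-1/8}$, the claim follows from this and (10) after decreasing $c$, because $e^{-c|Z|^2/2}=o(\beta)$.

Suppose $|Z|\le\beta^{-1/8}\le n^{1/8}$. Then $\mathbb Ee^{Z\cdot\mathbf X_k}=1+O(|Z|^2/n)$. Its Taylor expansion to order $d-1$ has remainder $O(|Z|^d\mathbb E\zeta_k^d)$. Take logarithms, use this with $d=3$ and $d=5$, and sum over $k$. We get $\Lambda=\Lambda^Ge^{\kappa+r}$, where
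$$|r|\le C(1+|Z|)^6\sum_k\big(\mathbb E\zeta_k^5+n^{-1}\mathbb E\zeta_k^3+n^{-3}\big)=o(\beta)(1+|Z|)^6$$
by (1). Both $\kappa$ and $r$ are bounded in this range. Hence $e^{\kappa+r}=1+\kappa+O(|\kappa|^2+|r|)$, which proves the claim. ∎

## 4. A regularized Kac–Rice formula

Fix a smooth even function $\chi$ with $1_{[-1/2,1/2]}\le\chi\le1_{[-1,1]}$. For $0<\delta\le1$ put
$$\phi_\delta(x)=\frac{\chi(x/\delta)}{\delta\int\chi},\qquad\Phi_\delta(x,y)=\phi_\delta(x)\,|y|\,\big(1-\chi(y/\sqrt\delta)\big),\qquad N^\delta(A)=\lambda\int_A\Phi_\delta(S(t))\,dt .$$
We abbreviate $\Phi=\Phi_{\delta_n}$, and also define
$$\Theta(x,y)=\delta_n^{-3/2}\chi\Big(\frac{x}{4\delta_n}\Big)\chi\Big(\frac{y}{4\sqrt{\delta_n}}\Big).$$
Let $W$ be a standard Gaussian vector in $\mathbb R^2$. Let $H_m$ be the monic Hermite polynomials for the standard Gaussian law. For a multi-index $\mathbf j=(j_1,j_2)$ put $H_{\mathbf j}(x)=H_{j_1}(x_1)H_{j_2}(x_2)$.

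### Inversion

Let $\Psi$ be $\Theta$, or $\Phi$ minus a fixed polynomial. The derivatives of order $p\ge0$ of $\Psi(x)/(4\cosh x_1\cosh x_2)$ have $L^1$ norm at most $C_p\delta_n^{-p}$. Apply Fourier inversion to this function, and use $4\cosh x_1\cosh x_2=\sum_{a\in\{\pm1\}^2}e^{a\cdot x}$. This gives
$$\Psi(x)=\int e^{z\cdot x}\,\nu(dz),\tag{11}$$
where $\nu$ is a complex measure on $\{\pm1\}^2+i\mathbb R^2$ whose density is bounded by $C_p(1+\delta_n|\operatorname{Im}z|)^{-p}$ for every $p$.

Thus $\nu$ has bounded density and total variation $O(\delta_n^{-2})$. Since $\delta_nK\sqrt n=n^\varepsilon$, its variation on $\{|\operatorname{Im}z|>K\sqrt n/2\}$ is smaller than every power of $1/n$. Consequently, when we integrate $\Lambda$ or its approximations against $\nu$ or $\nu\otimes\nu$, the frequencies $|\xi|>K\sqrt n$ and the terms $e^{-cn}$ contribute $O(n^{-10})$. We omit these contributions below.

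Gaussian integration by parts gives
$$\int z^{\mathbf j}e^{z\cdot z/2}\,\nu(dz)=\mathbb E\,\partial^{\mathbf j}\Psi(W)=\mathbb E\,\Psi(W)H_{\mathbf j}(W).\tag{12}$$

### Counting zeros

Suppose $f\not\equiv0$. Let $\mathcal C_\delta(A)$ be the number of zeros of $f'$ in $\overline A$ (with multiplicity) at which $|f|\le\delta$, plus the number of endpoints of $A$ at which $|f|\le\delta$. Then
$$0\le N^\delta(A)\le\int_A\phi_\delta(f)|f'|\le1+N'(A),\qquad\Big|N(A)-\int_A\phi_\delta(f)|f'|\Big|\le4\,\mathcal C_\delta(A).\tag{13}$$
To see this, cut $A$ at the zeros of $f'$. On each piece, the integral and the number of interior zeros both lie in $[0,1]$. They agree if $|f|>\delta$ at both ends of the piece, which fails for at most $2\mathcal C_\delta(A)$ pieces. The zeros of $f$ at ends of pieces have total multiplicity at most $2\mathcal C_\delta(A)$.

**Lemma 8.** *If $|A|\le1$ and $1/n\le\delta\le1$, then $\|N(A)-N^\delta(A)\|_2\le C\delta^{1/16}$.*

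*Proof.* By (13), the difference vanishes unless $|f|\le\delta$ at an endpoint, or some $t\in\overline A$ has $|f(t)|\le\delta$ and $|f'(t)|\le\sqrt\delta$.

The first event has probability $O(\sqrt\delta)$ by Lemma 5(a). On the second, either $F_2(A)>\delta^{-1/8}$, or $|(f,f')|\le C\delta^{3/8}$ at a point of a fixed grid of mesh at most $\sqrt\delta$, with $O(\delta^{-1/2})$ points. By (4) and Lemma 5(a), this has probability $O(\delta^{1/4}+\delta^{-1/2}\delta^{3/4})=O(\delta^{1/4})$.

The difference is bounded in $L^4$, by (13) and Lemma 5(c). Hölder's inequality finishes the proof. ∎

**Lemma 9.** *We have $\|N_n-N^{\delta_n}(J)\|_2=o(\sqrt n)$ and $\mathbb EN_n=\mu_n+o(\sqrt B)$.*

*Proof.* Write $\delta=\delta_n$ and $\mathcal I=\int_{\mathbb T}\Theta(S(t))\,dt$. We first show that $\|\mathcal I\|_2\le Cn$.

For $(s,t)\notin\mathcal B$, (10) and (11) give $\mathbb E\,\Theta(S(s))\Theta(S(t))\le C$. The support of $\Theta$ is covered by $O(\sqrt{\delta n})$ discs of radius $n^{-1/2}$. So for every pair $(s,t)$, Lemma 5(a) bounds the same expectation by $C\delta^{-3}\sqrt{\delta/n}=Cn^{3/4+5\varepsilon/2}$. As $\mathcal B$ has area $O(n^{1+16\varepsilon})$, we obtain $\mathbb E\mathcal I^2\le Cn^2$.

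Let $\Omega$ be the event that $f\not\equiv0$, that $\sup_{\mathbb T}|f''|\le n^{\varepsilon/2}$, and that every interval of length $2n^{-1/4}$ contains fewer than 100 zeros of $f'$. Each such interval lies in one of $O(n^{5/4})$ fixed intervals of length $4n^{-1/4}$. Hence (4) and Lemma 5(b) give $\mathbb P(\Omega^c)=O(n^{-10})$. Both counts are always $O(n)$, so $\Omega^c$ is negligible.

On $\Omega$, consider a critical point at which $|f|\le\delta$. Within distance $r=\sqrt\delta\,n^{-\varepsilon/2}$ of it we have $|f'|\le\sqrt\delta$ and $|f|\le2\delta$, and hence $\Theta(S)=\delta^{-3/2}$. These intervals of radius $r$ overlap at most 100 times. Therefore
$$\mathcal C_\delta(J)\le2+50\,n^{\varepsilon/2}\delta\,\mathcal I .$$
Also $0\le\phi_\delta(x)|y|-\Phi(x,y)\le C\delta\,\Theta(x,y)$. By (13), on $\Omega$,
$$|N_n-N^\delta(J)|\le8+Cn^{\varepsilon/2}\delta\,\mathcal I .$$
The right side has $L^2$ norm $O(n^{1/2-\varepsilon/2})$. This proves the first claim.

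For the mean, let $s$ be regular and apply Lemma 7 with $w=0$, together with (11) and (12). The cubic term vanishes because $\Phi$ is even. Since $\gamma^2\le C\beta$,
$$\mathbb E\Phi(S(s))=\mathbb E\Phi(W)+O(\beta)=\frac1\pi+O(\delta+\beta).$$
For every $s$, Lemma 5(a) gives
$$\|\Phi(S(s))\|_2\le C\delta^{-1}\|f'(s)\|_4\,\mathbb P(|f(s)|\le n^{-1/2})^{1/4}\le Cn^{3/8+\varepsilon}.$$
Hence
$$\int_{\{s\text{ irregular}\}}\|\Phi(S(s))\|_2\,ds=o(\sqrt n).\tag{14}$$
It follows that $\mathbb EN_n=\mu_n+O(n\beta)+o(\sqrt n)$. Finally, $n\beta=\sqrt{\beta B}=o(\sqrt B)$. ∎

## 5. Proof of Proposition 4

Let $\Pi_m$ be the projection, in $L^2$ of the law of $W$, onto the span of the $H_{\mathbf j}$ with $|\mathbf j|=m$. As $\delta\to0$,
$$\mathbb E\,\Phi_\delta(W)H_{\mathbf j}(W)\to(2\pi)^{-1/2}H_{j_1}(0)\,\mathbb E\big[|W_2|H_{j_2}(W_2)\big].$$
So $\Pi_m\Phi_\delta$ converges to a polynomial $q_m$, which vanishes for odd $m$. In particular,
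$$q_0=\frac1\pi,\qquad q_2(x)=\frac{H_2(x_2)-H_2(x_1)}{2\pi}.\tag{15}$$
Fix an even $M\ge2$, and put
$$Q=q_0+q_2+\dots+q_M,\qquad \Psi=\Phi-Q .$$
Then $\Psi$ is even, and its Hermite coefficients of order at most $M$ tend to zero as $n\to\infty$. Partition $J$ into intervals of length between $\frac12$ and 1, called *blocks*.

### The remainder

**Lemma 10.** *Write $\operatorname{Var}_G$ for the variance under the Gaussian array. Then*
$$\operatorname{Var}\int_J\Psi(S(t))\,dt=\operatorname{Var}_G\int_J\Psi(S(t))\,dt+o(B).$$

*Proof.* We compare covariances over products $A\times A'$ of blocks.

*Products that do not meet $\mathcal B$.* By (11),
$$\operatorname{Cov}\big(\Psi(S(s)),\Psi(S(t))\big)=\iint\big[\Lambda(z,w)-\Lambda(z,0)\Lambda(0,w)\big]\,\nu(dz)\,\nu(dw).$$
Since $\|R\|\le\frac12$, interpolating between $R$ and $0$ gives
$$\big|\Lambda^G(Z)-e^{(z\cdot z+w\cdot w)/2}\big|\le C\|R\|e^{-c|Z|^2}.$$
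By Lemma 7, the bracket minus its Gaussian counterpart therefore equals
$$e^{(z\cdot z+w\cdot w)/2}\big[\kappa(z,w)-\kappa(z,0)-\kappa(0,w)\big]+O\big((\rho+o(\beta))e^{-c|Z|^2}\big).$$
The polynomial here consists of monomials $z^{\mathbf j}w^{\mathbf j'}$ with $|\mathbf j|,|\mathbf j'|\ge1$ and $|\mathbf j|+|\mathbf j'|\le4$. By (12), such a monomial integrates to
$$\mathbb E[\Psi(W)H_{\mathbf j}(W)]\cdot\mathbb E[\Psi(W)H_{\mathbf j'}(W)].$$
Since $\Psi$ is even, this vanishes unless $|\mathbf j|=|\mathbf j'|=2$. In that case it is $o(1)$, and the coefficient of the monomial is $O(\beta)$. So the two covariances differ by at most $C\rho+o(\beta)$. By (5), the total contribution is $o(B)$.

*Products that meet $\mathcal B$.* By Lemma 6 there are $O(K^8n)$ of these. Put $\delta=\beta^{1/12}\ge\delta_n$ and $\Psi_1=\Phi_\delta-Q$. For both arrays, the block integrals of $\Psi(S)$ and $\Psi_1(S)$ are bounded in $L^2$. By Lemma 8 they differ by $O(\beta^{1/192})$ in $L^2$.

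The third derivatives of $\Psi_1(x)$ and of $\Psi_1(x)\Psi_1(x')$ are bounded by $C\delta^{-5}(1+|x|+|x'|)^C$. Replace the $Y_k$ by Gaussians one at a time, using Taylor's formula to second order. The first two moments match, and all the intermediate sums have bounded moments. Hence $\mathbb E\Psi_1(S(s))$ and $\mathbb E\Psi_1(S(s))\Psi_1(S(t))$ differ from their Gaussian values by at most
$$C\delta^{-5}\Big(\sum_k\mathbb E\zeta_k^3+n^{-1/2}\Big)\le C\beta^{1/12}.$$
Each such product thus contributes $O(\beta^{1/192})$ to the difference of the variances. Since $\beta\ge1/n$, the total is at most
$$CK^8n\beta^{1/192}\le CB\,n^{16\varepsilon-1/192}=o(B).\qquad∎$$

**Lemma 11.** *There are numbers $\eta_M\to0$ such that $\limsup_n\frac1n\operatorname{Var}_G\int_J\Psi(S(t))\,dt\le\eta_M^2$.*

*Proof.* We use two standard facts about the Gaussian array. If $g=\Pi_mg$, then $g(S(t))$ lies in the $m$-th Wiener chaos, and
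$$|\mathbb E\,g(S(s))g(S(t))|\le\|R(s-t)\|^m\|g\|^2 .\tag{16}$$
The inequality holds because this covariance is the quadratic form of $R^{\otimes m}$ on symmetric tensors. By (3) and (16), the components of $\Psi$ of orders $2\le m\le M$ contribute $o(n)$.

It remains to treat $\Pi_{>M}\Phi$. Put $V_A=\int_A(\Pi_{>M}\Phi)(S(t))\,dt$. This is the projection of $N^{\delta_n}(A)/\lambda$ onto the chaoses of order greater than $M$. Comparing $N^{\delta_n}(A)$ with $N^\delta(A)$ for fixed $\delta$, by Lemma 8, gives
$$\limsup_n\max_A\|V_A\|_2\le e_M:=\inf_{0<\delta\le1}\big(C\delta^{1/16}+\|\Pi_{>M}\Phi_\delta\|\big).$$
Clearly $e_M\to0$ as $M\to\infty$.

For distant blocks we need a bound on $\|\Pi_m\Phi\|$. Fourier inversion gives $|H_j(x)|e^{-x^2/2}\le\mathbb E|W_1|^j\le(2^jj!)^{1/2}$. So the $j$-th orthonormal Hermite coefficient of the probability density $\phi_{\delta_n}$ is at most $2^{j/2}$ in absolute value. Bessel's inequality in the second variable then gives $\|\Pi_m\Phi\|^2\le2^m$.

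By (3) and (16), if two blocks are at distance $d$ in $\mathbb T$ and $d$ exceeds a large absolute constant, then
$$|\mathbb EV_AV_{A'}|\le\sum_{m>M}(C/d)^m\le C'2^{-M}d^{-2}.$$
Summing over all pairs of blocks proves the lemma with $\eta_M^2=C(e_M^2+2^{-M})$, where $C$ does not depend on $M$. ∎

### The polynomial part

The tensors $v^{\otimes m}$ span the symmetric tensors. So each $q_m$ is a finite linear combination of functions $H_m(v\cdot x)$ with $|v|=1$. Fix such representations, using (15) for $m=2$. Define $P_{n,M}$ from $\lambda\int_J(Q-q_0)(S(t))\,dt$ by replacing each $H_m(v\cdot S(t))$ with
$$U_{m,v}(t)=\sum_{k_1,\dots,k_m\text{ distinct}}\ \prod_{j=1}^m v\cdot X_{k_j}(t).$$
For integers $j$ we have $|\int_Je^{ijt/n}dt|\le Cn/(1+|j|)$. This gives (2), so part (i) holds.

**Lemma 12.** *We have $\big\|\lambda\int_J(Q-q_0)(S(t))\,dt-L_n-P_{n,M}\big\|_2=o(\sqrt B)$.*

*Proof.* Write $x_k(t)=v\cdot X_k(t)$, so that $\sum_k\mathbb Ex_k(t)^2=1$.

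*Degree two.* Here $H_2(v\cdot S)-U_{2,v}=\sum_k(x_k^2-\mathbb Ex_k^2)$. Write $X_{k,1},X_{k,2}$ for the coordinates of $X_k$. Direct integration gives
$$\frac\lambda{2\pi}\int_J\big(X_{k,2}(t)^2-X_{k,1}(t)^2\big)\,dt=\frac{\ell}{2\sqrt3}\,\omega_k|Y_k|^2+O\big(|Y_k|^2/k\big).$$
After centering and summing over $k$, the main terms give $L_n$. The errors are independent, so their sum has variance at most $C\max_k\mathbb E|Y_k|^4=o(n)$.

*Degree $m\ge4$.* Consider the two formal power series in a scalar variable $z$,
$$\sum_m\frac{z^m}{m!}H_m(v\cdot S(t))=\prod_ke^{zx_k(t)-z^2\mathbb Ex_k(t)^2/2},\qquad\sum_m\frac{z^m}{m!}U_{m,v}(t)=\prod_k\big(1+zx_k(t)\big).$$
Multiply either series at $(s,z)$ by either series at $(t,w)$, and take expectations. In all four cases, independence gives a product over $k$ of series
$$1+zw\,\mathbb Ex_k(s)x_k(t)+(\text{terms of total degree}\ge3).$$
The coefficients of degree $d$ are $O(\mathbb E\zeta_k^d)$, by Hölder's inequality. Those of degree three are fixed multiples of third moments of $(x_k(s),x_k(t))$.

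Take formal logarithms and sum over $k$. The product becomes $\exp(rzw+h_3+h_4+\cdots)$, where $r=v\cdot R(s-t)v$ and $h_d$ is homogeneous of degree $d$. By Hölder's inequality and (1), the coefficients of $h_d$ are $O(\gamma)$ for $d=3$, $O(\beta)$ for $d=4$, and $o(\beta)$ for each $d\ge5$.

Now extract the coefficient of $z^mw^m$. One contribution is $r^m/m!$. Since $2m>4$, every other contribution either contains some $h_d$ with $d\ge5$, or contains $h_3$ or $h_4$ together with a further factor $rzw$, $h_3$ or $h_4$. So the coefficient is
$$r^m/m!+O(\rho)+o(\beta).$$
The main term is the same in all four cases. For $\Delta(t)=H_m(v\cdot S(t))-U_{m,v}(t)$ it therefore cancels, and $|\mathbb E\Delta(s)\Delta(t)|\le C\rho+o(\beta)$. By (5), $\mathbb E(\int_J\Delta)^2=o(B)$. ∎

Since $N^{\delta_n}(J)=\lambda\int_J\Psi(S)+\lambda\int_JQ(S)$, and $L_n$ and $P_{n,M}$ are centered, Lemmas 9–12 prove part (iii).

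For part (ii), take the Gaussian array, for which $B=8n$. By stationarity,
$$\frac1n\operatorname{Var}_G\Big(\lambda\int_JQ(S)\Big)=\lambda^2\int_{-\pi n}^{\pi n}\operatorname{Cov}_G\big(Q(S(u)),Q(S(0))\big)\frac{|J\cap(J+u)|}{n}\,du,$$
where the intersection is taken in $\mathbb T$. The covariance is a fixed polynomial in the entries of $R(u)$, and these converge for each $u$. It is $O((1+|u|)^{-2})$ by (3) and (16). By dominated convergence the expression tends to $\ell c_M$, for a constant $c_M$ that does not depend on $I$.

Since $\operatorname{Var}_GL_n/n\to4\ell^2/15$, Lemma 12 and orthogonality give (ii) with $\tau_M^2=\ell c_M-4\ell^2/15$. Finally, part (iii) with $\ell=1$ and the Granville–Wigman theorem give $|\sqrt{c_M}-\sqrt{c_G}|\le\eta_M$. Hence $\tau_M\to\tau$, and Proposition 4 is proved. ∎

## 6. Proofs of the theorems

### 6.1. Truncation preserving two moments

Let $(Y_k)$ be normalized and let $T\ge2$. Put $\pi_k=T^{-2}\mathbb E[|Y_k|^2;|Y_k|>T]$. Let $\mathcal A_k$ be the union of $\{|Y_k|>T\}$ and an auxiliary event of probability $\pi_k$ that is independent of everything else. Then
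$$\pi_k\le\mathbb P(\mathcal A_k)\le2\pi_k,\qquad\mathbb E[|Y_k|^2;\mathcal A_k]\le2\pi_kT^2 .$$
Set $Y_k'=Y_k$ outside $\mathcal A_k$. If $\pi_k>0$, set $Y_k'=m_k+\Sigma_k^{1/2}\sigma_k$ on $\mathcal A_k$. Here $m_k$ and $\Sigma_k$ are the conditional mean and covariance of $Y_k$ given $\mathcal A_k$, and $\sigma_k$ is an independent uniform element of $\{\pm1\}^2$.

The family $(Y_k')$ is normalized. Since $|m_k|^2+\operatorname{tr}\Sigma_k\le2T^2$, we have
$$|Y_k'|\le3T,\qquad\mathbb E[|Y_k'|^2;\mathcal A_k]\le2\pi_kT^2,\qquad\mathbb E[|Y_k'|^4;\mathcal A_k]\le18\pi_kT^4 .\tag{17}$$
Suppose that $(|Y_k|^2)$ is uniformly integrable, $T\to\infty$ and $T=o(\sqrt n)$. Then $\sup_k\pi_kT^2\to0$, so $(Y_k')$ is admissible.

Let $\mathcal G=\bigcap_{k\le n}\mathcal A_k^c$. On $\mathcal G$ the two families coincide.

### 6.2. Proof of Theorem 1

If the fourth moments of a normalized family are bounded, then every sum $P$ of multilinear forms of bounded degree satisfies
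$$\|P\|_4\le C\|P\|_2 .\tag{18}$$
Indeed, group the monomials by their largest index, so that $P=\sum_kY_k\cdot P_k(Y_1,\dots,Y_{k-1})$. The Burkholder and Minkowski inequalities give $\|P\|_4^2\le C\sum_k\|P_k\|_4^2$. Induction on the degree proves (18).

**Removing the truncation.** By uniform integrability we can choose $T\to\infty$ with $T=o(\sqrt n)$ such that
$$T^{-4}\sup_k\mathbb E[|Y_k|^4;|Y_k|>T]=o(n^{-2}).$$
Then $\mathbb P(\mathcal G^c)=o(1/n)$. By (17), $\sup_k\mathbb E[|Y_k|^4+|Y_k'|^4;\mathcal A_k]\to0$. In particular, the array $Y'$ has $B=O(n)$.

Passing from $Y$ to $Y'$ changes each of $N_n$, $L_n$ and $P_{n,M}$ by $o(\sqrt n)$ in $L^2$. For $N_n$ this follows from $N_n\le2n$. For $L_n$, the change is a sum of $n$ independent centered terms of variance $o(1)$. For $P_{n,M}$ it follows from (18) and Hölder's inequality. So Proposition 4 gives, for the original coefficients,
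$$\limsup_n n^{-1/2}\|N_n-\mu_n-L_n-P_{n,M}\|_2\le\eta_M .\tag{19}$$

**Mean and variance.** The variables $L_n$ and $P_{n,M}$ are centered and orthogonal. Letting $M\to\infty$ in (19) gives $\mathbb EN_n=\mu_n+o(\sqrt n)$ and
$$\frac{\operatorname{Var}N_n}n=\tau^2+s_n^2+o(1),\qquad s_n^2:=\frac{\operatorname{Var}L_n}n=\frac{\ell^2}{12n}\sum_k\omega_k^2\big(\mathbb E|Y_k|^4-4\big).$$
This is (a).

**Gaussian limit.** We claim that for fixed $x,y\in\mathbb R$, the variable $F=(xL_n+yP_{n,M})/\sqrt n$ satisfies
$$\mathbb Ee^{iF}=\exp\big(-\tfrac12x^2s_n^2-\tfrac12y^2\tau_M^2\big)+o(1).\tag{20}$$
Put $\theta_k=|Y_k|^2-2$, and regard $F$ as a function of the vectors $(Y_k,\theta_k)\in\mathbb R^3$. Replace these vectors one at a time by independent centered Gaussian vectors with the same covariance matrices.

At step $k$ we have $F=F_k+D_k\cdot Y_k+d_k\theta_k$, where $d_k=O(n^{-1/2})$ is deterministic and $(F_k,D_k)$ is independent of the $k$-th vector. By (2), $\mathbb E|D_k|^2\le C/n$, so $\|D_k\|_4\le Cn^{-1/2}$ by (18). The Taylor terms of order at most two agree. Thus step $k$ changes $\mathbb Ee^{iF}$ by at most
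$$Cn^{-3/2}+C\,\mathbb E\min\big(\theta_k^2/n,\ |\theta_k|^3/n^{3/2}\big).$$
By uniform integrability this is $o(1/n)$, uniformly in $k$.

After all the replacements, $L_n$ lies in the first Wiener chaos, and the degree-$m$ part of $P_{n,M}$ lies in the $m$-th. We use the theorems of Nualart–Peccati and Peccati–Tudor [NP, Theorems 5.2.7 and 6.2.3]. They state that multiple Wiener integrals of distinct fixed orders converge jointly to independent Gaussians, provided that their variances converge and that each kernel $a$ of order $m$ satisfies $\|a\otimes_ra\|\to0$ for $1\le r<m$.

To check the last condition, view $a$ as a matrix $\mathsf A$ with $r$ row indices and $m-r$ column indices. By (2), its absolute row sums are at most $Cn^{(1-m)/2}n^{m-r-1}\log n$, and its absolute column sums are at most $Cn^{(1-m)/2}n^{r-1}\log n$. Schur's test gives $\|\mathsf A\|_{\rm op}\le Cn^{-1/2}\log n$. Since $\|\mathsf A\|_{\rm HS}\le C$,
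$$\|a\otimes_ra\|=\|\mathsf A^{\mathsf T}\mathsf A\|_{\rm HS}\le\|\mathsf A\|_{\rm op}\|\mathsf A\|_{\rm HS}\to0 .$$
All the variances are bounded, so every subsequence has a further subsequence along which they converge. This proves (20).

Combining (19) and (20), and letting $M\to\infty$, we obtain
$$\mathbb E\exp\Big(ix\frac{L_n}{\sqrt n}+iy\frac{N_n-\mu_n-L_n}{\sqrt n}\Big)=\exp\big(-\tfrac12x^2s_n^2-\tfrac12y^2\tau^2\big)+o(1).$$
This is (c). Taking $x=y$, using (a), and passing to subsequences along which $s_n$ converges gives (b). ∎

### 6.3. Proof of Theorem 2

If $\mathbb E|Y_1|^4<\infty$, apply Theorem 1(a). So assume $\mathbb E|Y_1|^4=\infty$. Let $g$ be a bounded, compactly supported Borel function on $\mathbb R^2$ with
$$\mathbb Eg(Y_1)=0,\qquad\mathbb E[g(Y_1)Y_1]=0,\qquad\mathbb Eg(Y_1)^2=1 .$$
Put $\Gamma=\mathbb E[g(Y_1)Y_1Y_1^{\mathsf T}]$.

The trace of $\Gamma$ can be made arbitrarily large. Indeed, the functional $g\mapsto\mathbb E[g(Y_1)|Y_1|^2]$ on bounded compactly supported functions is unbounded in the $L^2$ norm, as the functions $|y|^21_{|y|\le r}$ show. It remains unbounded on the common kernel of finitely many continuous functionals, because that kernel has a finite-dimensional complement with a continuous projection. It therefore suffices to prove that
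$$\liminf_n\frac{\operatorname{Var}N_n}{n}\ge\Big(\frac{2\ell\operatorname{tr}\Gamma}{5\sqrt3}\Big)^2.\tag{21}$$

Since $\mathbb E|Y_1|^2<\infty$, we can choose $T\to\infty$ with $T=o(\sqrt n)$ and $n\pi_1\to0$. Let $S$ and $X_k$ refer to the admissible array $Y'$. Put
$$V=1_{\mathcal G}\sum_k\omega_kg(Y_k).$$
For large $n$, the support of $g$ lies in the disc of radius $T$. Then $\mathbb EV=0$ and $\mathbb EV^2\le\sum\omega_k^2\le n$. Let $J_{\rm reg}$ be the set of regular points of $J$. Since $Y=Y'$ on $\mathcal G$, Lemma 9 and (14) give
$$\operatorname{Cov}(N_n,V)=\lambda\int_{J_{\rm reg}}\mathbb E[\Phi(S(t))V]\,dt+o(n).\tag{22}$$

For $z\in\{\pm1\}^2+i\mathbb R^2$, independence gives
$$\mathbb E[e^{z\cdot S(t)}V]=(1-\pi_1)\sum_k\omega_k\,\mathbb E\big[g(Y_1)e^{z\cdot C_k(t)Y_1/\sqrt n}\big]\prod_{j\ne k}\mathbb E\big[e^{z\cdot X_j(t)};\mathcal A_j^c\big].$$
By the conditions on $g$, the first expectation on the right equals
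$$\frac1{2n}\,z\cdot C_k(t)\Gamma C_k(t)^{\mathsf T}z+O(|z|^3n^{-3/2}).$$
Each factor of the product equals $\mathbb Ee^{z\cdot X_j(t)}+o(1/n)$, uniformly in $z$. Hence the product is always bounded, and for fixed $z$ it tends to $e^{z\cdot z/2}$, uniformly in $k$ and $t$. For regular $t$ and $|\operatorname{Im}z|\le K\sqrt n$, it is at most $Ce^{-c|z|^2}+Ce^{-cn}$ in modulus, by (8) and (9).

Averaging over the rotations gives
$$\frac1n\int_JC_k(t)\Gamma C_k(t)^{\mathsf T}dt=\pi\ell\,(\operatorname{tr}\Gamma)\operatorname{diag}(1,1+\omega_k)+O(1/k).$$
So, for fixed $z$,
$$\frac1n\int_{J_{\rm reg}}\mathbb E[e^{z\cdot S(t)}V]\,dt\longrightarrow\frac{2\pi\ell}5(\operatorname{tr}\Gamma)\,z_2^2\,e^{z\cdot z/2}.$$
Integrate against the measure $\nu$ that represents $\Phi$ in (11). Its density is bounded uniformly in $n$. After we discard the high frequencies and the terms $e^{-cn}$, the bounds above allow dominated convergence for the difference of the two sides. By (12) and (15), $\int z_2^2e^{z\cdot z/2}\nu(dz)\to1/\pi$. Thus (22) yields
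$$\frac{\operatorname{Cov}(N_n,V)}n\longrightarrow\frac{2\ell\operatorname{tr}\Gamma}{5\sqrt3}.$$
Since $\operatorname{Cov}(N_n,V)^2\le n\operatorname{Var}N_n$, this proves (21). ∎

### 6.4. Proof of Theorem 3

Let $U(x)=\mathbb E[|Y_1|^4;|Y_1|^2\le x]$. We use the following facts on domains of attraction [F, Section XVII.5]:

- $U$ is regularly varying of index $2-\alpha$;
- $nU(a_n)/a_n^2$ has a finite positive limit;
- since $\alpha>1$, we have $x\,\mathbb E[|Y_1|^2;|Y_1|^2>x]=O(U(x))$ as $x\to\infty$.

As $U(x)\to\infty$, we have $\sqrt n=o(a_n)$. The law of large numbers gives $a_n=o(n)$.

Fix $r\ge1$ and truncate at $T=\sqrt{ra_n}$. The array $Y'$ is admissible, and $\pi_1\le CU(ra_n)/(ra_n)^2$. Hence, with $C$ independent of $r$,
$$\limsup_n\mathbb P(\mathcal G^c)\le Cr^{-\alpha}.$$
By (17), $B\le CnU(ra_n)=O(a_n^2)$ for fixed $r$. Proposition 4 with $M=2$ shows that, for the array $Y'$,
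$$\|N_n-\mu_n-L_n\|_2=O(\sqrt n)+o(a_n)=o(a_n).$$
The two arrays agree on $\mathcal G$. Letting $n\to\infty$ and then $r\to\infty$, we conclude that $(N_n-\mu_n-L_n)/a_n\to0$ in probability for the original coefficients.

By the functional limit theorem for i.i.d. sums, the processes $a_n^{-1}\sum_{k\le nu}(|Y_k|^2-2)$, $0\le u\le1$, converge to $\mathcal L$ in the Skorokhod topology. Summation by parts then gives
$$\frac{L_n}{a_n}\Longrightarrow\frac\ell{2\sqrt3}\Big(2\mathcal L(1)-\int_0^16u\,\mathcal L(u)\,du\Big)=\frac\ell{2\sqrt3}\int_0^1(3u^2-1)\,d\mathcal L(u).\qquad∎$$
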